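\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\def\RR{{\mathbb{R}}}
\def\CC{{\mathbb{C}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\trace}{\mathop{\rm tr}}
\newcommand{\re}{\mathop{\rm Re}}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}

\title{Relative approximation of moment polytopes \\ and quantum marginal problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In this paper, we study membership in the moment polytope of a representation at relative accuracy.
Scaling algorithms decide membership up to an additive error, in time polynomial in the inverse of that error.
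They therefore give no polynomial bound for resolving exponentially small eigenvalues.
We give a deterministic algorithm for every connected reductive group.
It attains relative error $\epsilon$ and additive error $\delta$ in time polynomial in the input size, $1/\epsilon$, and $\log(1/\delta)$.
It returns either a vector with approximately the prescribed spectrum, or an exactly valid inequality that separates the target from the polytope.
For the one-body quantum marginal problem, the running time is polynomial in the total number of eigenvalues, for any number of parties, and the state is returned as a matrix product state.
The proof shows that a Bregman divergence of the log-determinant barrier, composed with the moment map, has a descent direction unless it yields such an inequality.
\end{abstract}

Keywords: Moment polytope, quantum marginal problem, Kronecker polytope, relative error, barrier function, recession function, matrix product state

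\section{Introduction}
Let a connected reductive group $G$, with maximal compact subgroup $K$, act linearly on a complex vector space $V$.
A nonzero vector $v$ defines the {\em Kempf-Ness function} $f_v$, a geodesically convex function on $G/K$.
The spectra of its gradients fill, up to closure, a convex polytope $\Delta_v$.
The union $\Delta$ of all $\Delta_v$ equals $\Delta_v$ for generic $v$, and is called the {\em moment polytope of the representation}~\cite{Brion,NessMumford}.
For a tensor product of $d$ spaces, $\Delta$ consists of the possible spectra of the $d$ marginals of a pure state.
Membership in $\Delta$ is then the {\em one-body quantum marginal problem}~\cite{Klyachko}, and for $d=3$ it is the asymptotic positivity problem for Kronecker coefficients.

Hirai~\cite{Hirai} described these polytopes by the recession function $f_v^{\infty}$.
He showed that finding a violated inequality is a convex optimization problem on the Euclidean building at infinity of $G/K$, and asked for algorithms that solve it.
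Membership in $\Delta$ belongs to ${\rm NP}\cap{\rm coNP}$~\cite{BCMW}.
The general algorithms in the literature~\cite{BFGOWW_tensor,BFGOWW} move a randomly chosen vector along its orbit, and attain additive error $\epsilon$ in time polynomial in $\dim V$ and $1/\epsilon$.
The recent method of Do\u{g}an, Sakabe, and Walter~\cite{DSW} optimizes symmetric convex functions over $\Delta_v$, also with polynomial dependence on the inverse accuracy.
Franks and Reichenbach~\cite{FranksReichenbach} found obstacles to high precision for such orbit methods.
For operator scaling, Franks~\cite{Franks} analyzed a relative error, with a bound polynomial in the inverse of the smallest eigenvalue.

An additive error hides much of the polytope.
For example, the decreasingly ordered marginal spectra $\lambda^{1},\lambda^{2},\lambda^{3}$ of a tripartite pure state satisfy
\begin{equation}\label{eqn:tails}
\sum_{l>ab}\lambda^{3}_l\leq\sum_{i>a}\lambda^{1}_i+\sum_{j>b}\lambda^{2}_j \quad (a,b\geq1).
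\end{equation}
If the target spectra decay geometrically, as thermal spectra do, then (\ref{eqn:tails}) can fail by a large factor while both sides are exponentially small.
An additive algorithm must be run at exponentially small error to notice this.

The commutative case suggests a remedy.
If $G$ is a torus, then $f_v$ is a log-sum-exp function and $\Delta$ is the convex hull $P$ of the weights.
Gradient descent on $f_v$ measures errors in a fixed Euclidean norm.
A logarithmic barrier measures them relative to the distances from the target to the facets of $P$, and the time to approach a facet is logarithmic in that distance.
For a noncommutative group, $\Delta$ is a subset of $P$ with many more facets, for which no efficiently computable barrier is known.

We show that a barrier for $P$ already suffices to approximate $\Delta$ in this relative sense.
Given a rational dominant point $p\in P$ and $\epsilon,\delta\in(0,1)$, our algorithm returns one of the following (Theorem~\ref{thm:polytope}):
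\begin{itemize}
\item[(a)] A vector $w\in V$ whose normalized spectrum $\lambda\in\Delta$ satisfies
\begin{equation}\label{eqn:relative}
|\ell(\lambda)-\ell(p)|\leq\epsilon\,\ell(p)+\delta \quad\mbox{for every affine function }\ell:P\to[0,1].
\end{equation}
\item[(b)] A rational inequality that is valid on $\Delta$ and violated by $p$.
\end{itemize}
The algorithm is deterministic, and its running time is polynomial in the input size, $1/\epsilon$, and $\log(1/\delta)$.
For tensors, (\ref{eqn:relative}) with a suitable $\delta$ matches every positive eigenvalue within a factor $1\pm O(\epsilon)$, however small that eigenvalue is.

The paper is organized as follows.
In Section~\ref{sec:cones}, we attach to the target $p$ a potential function $\Phi$ on $V$, built from the conjugate of the log-determinant barrier.
We minimize $\Phi$ over the whole space $V$ rather than over an orbit.
Although $\Phi$ is not convex, we show that one of three things holds at each iterate: the spectrum is close to $p$, an explicit step decreases $\Phi$ by an inverse polynomial amount, or a slight shift of the gradient is a separating inequality.
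The number of steps does not depend on $\dim V$.

The criterion by which we recognize a valid inequality is that of Ressayre~\cite{Ressayre}; see also \cite{BCMW,VergneWalter}.
Its relation to the Hessian of the moment map at exact critical points is due to Vergne and Walter~\cite{VergneWalter}, and the local-to-global principle behind it is classical~\cite{Atiyah,Kirwan}.
Our contribution is a quantitative form of this principle that is uniform over all scales of the spectrum (Proposition~\ref{prop:second}).
It needs no lower bound on the eigenvalues or on their gaps.

In Section~\ref{sec:marginal}, we apply this to moment polytopes and to linear constraints on them.
We then treat the quantum marginal problem with any number of parties.
Here $\dim V$ is exponential in the input size, and we run the algorithm on matrix product states.
The running time becomes polynomial in the sum of the local dimensions (Theorem~\ref{thm:marginal}), whereas that of tensor scaling is polynomial in their product.

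These results answer Hirai's question only in part.
We do not decide exact membership in $\Delta$ in polynomial time, and we do not treat $\Delta_v$ for a prescribed nongeneric $v$.

\section{Convex analysis on moment cones}\label{sec:cones}

\subsection{Moment cones}
Let $G\subseteq GL(n,\CC)$ be a connected reductive algebraic group that is closed under the adjoint $(\cdot)^{\dagger}$ and contains the nonzero scalar matrices.
Let $K:=G\cap U(n)$, let $\fg$ and $\fu$ be the Lie algebras of $G$ and $K$, and let $\fp:=i\fu$.
After a unitary change of basis, the diagonal matrices in $\fp$ form a maximal commutative subspace $\fa$.

Fix positive roots $\alpha>0$.
Choose root vectors with $E_{-\alpha}=E_{\alpha}^{\dagger}$ such that $\alpha^{\vee}:=[E_{\alpha},E_{-\alpha}]$ satisfies $\alpha(\alpha^{\vee})=2$.
Let $\fn^{+}$ and $\fn^{-}$ be the complex spans of $E_{\alpha}$ and of $E_{-\alpha}$, respectively, over $\alpha>0$.
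Each $\xi\in\fp$ is written as $\xi_0+\xi_++\xi_+^{\dagger}$ with $\xi_0\in\fa$ and $\xi_+\in\fn^+$.
We regard $\fa^*$ as the space of functionals on $\fp$ that depend only on $\xi_0$.

A point $\lambda\in\fa^*$ is {\em dominant} if $\lambda(\alpha^{\vee})\geq0$ for all $\alpha>0$.
The $K$-orbit of $\nu\in\fp^*$ has a unique dominant point $s(\nu)$, which we call the {\em spectrum} of $\nu$.
By Kostant's theorem~\cite{Kostant}, the restriction to $\fa$ of any point of this orbit lies in the convex hull of the Weyl group orbit of $s(\nu)$.
Hence, if $g\in\fa$ satisfies $\alpha(g)\leq0$ for all $\alpha>0$, then
\begin{equation}\label{eqn:Kostant}
s(\nu)(g)\leq\nu(kgk^{\dagger})\quad(k\in K).
\end{equation}

Let $\chi_i\in\fa^*$ be the $i$-th diagonal entry, and let $\kappa:=\sum_{i=1}^n\chi_i$ be the trace.
Let $W$ be the convex cone generated by $\chi_1,\ldots,\chi_n$.
We write $\lambda\leq\lambda'$ if $\lambda'-\lambda\in W$.

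Let $V=\bigoplus_{\omega}V_{\omega}$ be a rational representation of $G$, decomposed into weight spaces.
It carries a $K$-invariant inner product, linear in the second argument.
We write $Xv$ for the action of $X\in\fg$ on $v\in V$.
Throughout, we assume that {\em every weight $\omega$ belongs to $W\setminus\{0\}$}.
Every element of $\fp$ is $K$-conjugate to one in $\fa$.
Thus a positive (semi)definite matrix in $\fp$ acts on $V$ as a positive (semi)definite operator.

\begin{Ex}\label{ex:two}
The assumption holds in the following two cases.
\begin{itemize}
\item[(1)] $V=\CC^n$ is the defining representation. Every representation takes this form once the group is replaced by its image and the scalars are added.
\item[(2)] $G=GL(n_1,\CC)\times\cdots\times GL(n_d,\CC)$ is block diagonal with $n=\sum_a n_a$, and $V=\CC^{n_1}\otimes\cdots\otimes\CC^{n_d}$. Here $W=\RR^n_+$ and $\kappa$ is the all-ones vector.
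\end{itemize}
\end{Ex}

The {\em moment map} $\mu:V\to\fp^*$ and the {\em moment cone} $C$ are defined by
\[
\mu(w)(\xi):=\langle w,\xi w\rangle,\qquad C:=\{s(\mu(w))\mid w\in V\}.
\]
The restriction of $\mu(w)$ to $\fa$ is $\sum_{\omega}\|w_{\omega}\|^2\omega$, where $w_{\omega}$ is the component of $w$ in $V_{\omega}$. Hence $C\subseteq W$.

We use the following form of Mumford's theorem~\cite{Brion,NessMumford}.
The spectra $s(\mu(w))$ of unit vectors $w$ form a rational convex polytope.
For each rational point $\lambda$ of it, there are an integer $j>0$ and a nonzero polynomial on $V$ that is invariant under $\exp\fn^-$ and all of whose monomials have weight $j\lambda$.
Here the weight of a monomial in the coordinates of a weight basis is the sum of the weights of the corresponding basis vectors.

We call $y\in\fa$ {\em valid} if $\lambda(y)\geq0$ for all $\lambda\in C$.

\begin{Lem}[{see \cite{Ressayre,VergneWalter}}]\label{lem:valid}
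For $y\in\fa$, let $Y:=\bigoplus_{\omega(y)\geq0}V_{\omega}$.
If $\fn^-v+Y=V$ for some $v\in Y$, then $y$ is valid.
\end{Lem}
\begin{proof}
The action map $\exp\fn^-\times Y\to V$ is a submersion at $(I,v)$, so its image contains an open set.
Thus a nonzero $\exp\fn^-$-invariant polynomial does not vanish identically on $Y$, and one of its monomials involves only coordinates of $Y$.
For the polynomial in Mumford's theorem, this gives $j\lambda(y)\geq0$.
The rational points are dense in the polytope, which generates $C$.
\end{proof}

\begin{Rem}
In the notation of \cite{Hirai}, the lemma has the following meaning.
A generic $v\in V$ is $zv'$ with $z\in\exp\fn^-$ and $v'\in Y$.
The function $f_v$ is bounded above along the ray $t\mapsto z^{-\dagger}e^{-ty}z^{-1}$, so $f_v^{\infty}\leq0$ at its endpoint.
The inner product of this endpoint with a dominant point $p$ is $-p(y)$.
If $p(y)<0$, the endpoint therefore witnesses $p\notin B(f_v^{\infty})$.
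Our algorithm finds $y$ without computing $z$.
\end{Rem}

\subsection{The barrier and its conjugate}
For a positive definite $h\in\fa$, define the local norms
\[
\|X\|_h:=\|h^{-1/2}Xh^{-1/2}\|_{\rm F}\quad(X\in\fg),\qquad |u|_h:=\langle u,hu\rangle^{1/2}\quad(u\in V).
\]
Let $\|\cdot\|_h^*$ be the dual norm on $\fp^*$, and let $e_{\alpha}:=\|E_{\alpha}\|_h=\|E_{-\alpha}\|_h$.
Distinct root vectors have disjoint supports as matrices, and have zero diagonals.
So they are orthogonal to each other and to $\fa$.

For $\xi\in\fp$, both matrices $\|\xi\|_h h\pm\xi$ are positive semidefinite, and so are their actions on $V$.
Splitting $X\in\fg$ into Hermitian and skew-Hermitian parts, we obtain
\begin{equation}\label{eqn:basic}
|\langle u,\xi v\rangle|\leq\|\xi\|_h|u|_h|v|_h,\qquad
|\langle u,Xv\rangle|\leq2\|X\|_h|u|_h|v|_h.
\end{equation}
In particular, $\|\mu(u)\|_h^*\leq|u|_h^2$.

Define a $K$-invariant convex function $\beta:\fp^*\to\RR\cup\{\infty\}$ by
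\[
\beta(\nu):=n+\sup\{\log\det\xi-\nu(\xi)\mid\xi\in\fp,\ \xi\succ0\}.
\]
Up to a constant and the sign of $\nu$, this is the Legendre-Fenchel conjugate of the barrier $-\log\det$; see \cite{NN}.

\begin{Lem}\label{lem:barrier}
Suppose that $m\in\fa^*$ satisfies $m\geq\delta\kappa$ for some $\delta>0$.
\begin{itemize}
\item[(1)] The supremum in $\beta(m)$ is attained at a unique point $h=h(m)$, which belongs to $\fa$. We have $m=\sum_i\chi_i/h_i$, $m(h)=n$, and $\beta(m)=\log\det h$.
\item[(2)] $m(\alpha^{\vee})=-\alpha(h)e_{\alpha}^2$ for every $\alpha>0$.
\item[(3)] For $\nu\in\fp^*$ with $\|\nu\|_h^*\leq1/2$, we have
\[
\beta(m+\nu)\leq\beta(m)-\nu(h)+\tfrac12(\|\nu\|_h^*)^2+(\|\nu\|_h^*)^3.
\]
\end{itemize}
\end{Lem}
\begin{proof}
(1). The objective is strictly concave, and $m(\xi)\geq\delta\trace\xi$ for $\xi\succ0$.
So there is a unique maximizer $h$.
It is fixed by the maximal torus, since $m$ is, and hence belongs to $\fa$.
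The optimality condition reads $m(\xi)=\trace h^{-1}\xi$ for $\xi\in\fp$.

(2). From $h^{-1}E_{\alpha}-E_{\alpha}h^{-1}=-\alpha(h)h^{-1}E_{\alpha}h^{-1}$, we obtain
\[
m(\alpha^{\vee})=\trace\,(h^{-1}E_{\alpha}-E_{\alpha}h^{-1})E_{\alpha}^{\dagger}=-\alpha(h)e_{\alpha}^2.
\]

(3). Write $\nu(\xi)=\trace h^{-1}\eta h^{-1}\xi$ with $\eta\in\fp$, and put $A:=h^{-1/2}\eta h^{-1/2}$.
Then $\|A\|_{\rm F}=\|\nu\|_h^*$ and $\trace A=\nu(h)$.
Moreover, $(m+\nu)(\xi)=\trace h^{-1/2}(I+A)h^{-1/2}\xi$.
Taking the supremum over all positive definite matrices gives $\beta(m+\nu)\leq\log\det h-\log\det(I+A)$.
Now apply $-\log(1+a)\leq-a+a^2/2+|a|^3$, valid for $|a|\leq1/2$, to the eigenvalues of $A$.
\end{proof}

Part (2) expresses the spectral gaps of $m$ in terms of the local norm.
This identity is the reason that no lower bound on the gaps will be needed.

\subsection{The potential function}
Fix $\epsilon,\delta\in(0,1)$ and a dominant target $p$ with $0\leq p\leq\kappa$.
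Put $q:=p+\delta\kappa$ and $g:=h(q)$.
For $w\in V$, put
\[
\lambda:=s(\mu(w)),\quad m:=\lambda+\delta\kappa,\quad h:=h(m),\quad r_i:=g_i/h_i.
\]
By Lemma~\ref{lem:barrier}~(2), $\alpha(g)\leq0$ and $\alpha(h)\leq0$ for all $\alpha>0$.
The {\em potential} of $w$ is the Bregman divergence of $\beta$ between $m$ and $q$:
\begin{equation}\label{eqn:Phi}
\Phi(w):=m(g)+\beta(m)-\beta(q)-n=\sum_{i=1}^n(r_i-1-\log r_i)\geq0.
\end{equation}
We use the parameters
\[
\sigma:=\frac{\epsilon^2}{16n},\qquad\theta:=\frac{\sigma}{100n},\qquad L:=2n\log(2/\delta)+2.
\]

\begin{Lem}\label{lem:Phi}
\begin{itemize}
\item[(1)] $\Phi(0)\leq n\log(2/\delta)$. If $\Phi(w)\leq\Phi(0)$, then $r_i\leq L$ for all $i$.
\item[(2)] If $|r_i-1|\leq\epsilon$ for all $i$, then
\begin{equation}\label{eqn:close}
(1-\epsilon)(p+\delta\kappa)\leq s(\mu(w))+\delta\kappa\leq(1+\epsilon)(p+\delta\kappa).
\end{equation}
\end{itemize}
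\end{Lem}
\begin{proof}
(1). At $w=0$ we have $h=I/\delta$ and $m(g)=\delta\kappa(g)\leq q(g)=n$.
Since $q(I)\leq2n$, the choice $\xi=I/2$ gives $\beta(q)\geq-n\log2$.
This bounds $\Phi(0)$.
The second claim follows from $r-1-\log r\geq r/2-1$.

(2). We have $q=\sum_i\chi_i/g_i$ and $m=\sum_ir_i\chi_i/g_i$.
\end{proof}

Since $\Phi$ is $K$-invariant, we may assume that $w$ is {\em aligned}, that is, $\mu(w)=\lambda$.
We do so for the rest of this subsection.
Note that $|w|_h^2=\lambda(h)\leq n$.

Consider a step $w+tu$ with $|u|_h\leq1$ and $0<t\leq1/(6\sqrt n)$.
The moment map changes by
\[
\nu:=tD+t^2\mu(u),\qquad\mbox{where } D(\xi):=2\re\langle u,\xi w\rangle.
\]
By (\ref{eqn:basic}), $\|D\|_h^*\leq2\sqrt n$ and $\|\nu\|_h^*\leq3\sqrt n\,t\leq1/2$.
We combine (\ref{eqn:Kostant}) and Lemma~\ref{lem:barrier}~(3) with the $K$-invariance of $\beta$ and $\kappa$.
For every $K$-conjugate $g'$ of $g$, this gives
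\begin{equation}\label{eqn:descent}
\Phi(w+tu)-\Phi(w)\leq\lambda(g'-g)+\nu(g'-h)+\tfrac12(\|\nu\|_h^*)^2+(\|\nu\|_h^*)^3.
\end{equation}

Let $H:=g-h$, which is the gradient of the divergence with respect to $m$.
For a weight $\omega$, let $r_{\omega}:=\omega(g)/\omega(h)$, so that $\omega(H)=(r_{\omega}-1)\omega(h)$.
Since $\omega\in W$, we have $r_{\omega}\leq\max_ir_i$.
A {\em preconditioner} is an operator $Q$ that acts on each $V_{\omega}$ by a scalar $Q_{\omega}$ with $1/9\leq Q_{\omega}\omega(h)\leq1$.
Fix one, and put
\[
\gamma:=\langle Hw,QHw\rangle^{1/2}.
\]

\begin{Prop}\label{prop:first}
Suppose that $\gamma\geq\theta^2$ and $\Phi(w)\leq\Phi(0)$.
For $u:=-QHw/\gamma$ and $t:=\theta^2/(L+9n)$, we have $\Phi(w+tu)\leq\Phi(w)-\theta^4/(L+9n)$.
\end{Prop}
\begin{proof}
We have $|u|_h\leq1$, $D(H)=-2\gamma$, and $\mu(u)(H)\leq L$.
With $g'=g$, the right-hand side of (\ref{eqn:descent}) is at most $-2\theta^2t+(L+9n)t^2$.
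\end{proof}

We turn to the case $\gamma\leq\theta^2$. Define
\[
y:=g-(1-\sigma)h,\qquad
V_-:=\bigoplus_{r_{\omega}<1-\sigma}V_{\omega},\qquad
V^0:=\bigoplus_{|r_{\omega}-1|\leq\theta}V_{\omega}.
\]
Then $V_-$ is the sum of the weight spaces with $\omega(y)<0$, and it is orthogonal to $V^0$.
Let $w^0$ be the projection of $w$ to $V^0$.
From $\sum_{\omega}(r_{\omega}-1)^2\omega(h)\|w_{\omega}\|^2\leq9\gamma^2\leq9\theta^4$, we obtain
\begin{equation}\label{eqn:cold}
|w-w^0|_h\leq3\theta,\qquad|\lambda(H)|\leq3\theta^2\sqrt n.
\end{equation}
For $u,v\in V$, let
\[
R(u,v):=\Bigl(\sum_{\alpha>0}\frac{|\langle u,E_{-\alpha}v\rangle|^2}{e_{\alpha}^2}\Bigr)^{1/2}
=\max\{|\langle u,Xv\rangle|\mid X\in\fn^-,\ \|X\|_h\leq1\}.
\]
By (\ref{eqn:basic}) and (\ref{eqn:cold}),
\begin{equation}\label{eqn:R}
|R(u,w)-R(u,w^0)|\leq6\theta|u|_h.
\end{equation}

\begin{Prop}\label{prop:cut}
Suppose that $\gamma\leq\theta^2$.
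\begin{itemize}
\item[(1)] If $|r_i-1|>\epsilon$ for some $i$, then $p(y)\leq-\epsilon^2/4$.
\item[(2)] If $R(u,w)\geq7\theta|u|_h$ for all $u\in V_-$, then $y$ is valid.
\end{itemize}
\end{Prop}
\begin{proof}
(1). We have $q(y)=n-(1-\sigma)\sum_i1/r_i$ and $m(y)=\sum_ir_i-(1-\sigma)n$.
Since $p=q-m+\lambda$, it follows that
\[
p(y)=-(1-\sigma)\sum_i\frac{(r_i-1)^2}{r_i}+\sigma\Bigl(n-\sum_ir_i\Bigr)+\lambda(H)+\sigma\lambda(h).
\]
The first sum is at least $\epsilon^2/2$.
By (\ref{eqn:cold}), $p(y)\leq-(1-\sigma)\epsilon^2/2+2\sigma n+3\theta^2\sqrt n\leq-\epsilon^2/4$.

(2). By (\ref{eqn:R}), no nonzero vector of $V_-$ is orthogonal to $\fn^-w^0$.
Hence $\fn^-w^0+V_-^{\bot}=V$, and Lemma~\ref{lem:valid} applies with $v=w^0$.
\end{proof}

In the remaining case, some $u\in V_-$ is almost orthogonal to $\fn^-w$.
A step along $u$ gains at least $\sigma t^2$ from the term $t^2\mu(u)(H)$.
However, $u$ need not be orthogonal to $\fn^+w$, so the quadratic term in (\ref{eqn:descent}) can be much larger than this gain.
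We cancel that term by rotating $g$.

\begin{Prop}\label{prop:second}
There is an absolute constant $c>0$ with the following property.
Suppose that $\gamma\leq\theta^2$, and that $u\in V_-$ satisfies $|u|_h=1$, $R(u,w)\leq7\theta$, and $\re\langle u,Hw\rangle\leq0$.
For $t:=c\sigma^4/n^8$, we have $\Phi(w+tu)\leq\Phi(w)-\sigma t^2/4$.
\end{Prop}
\begin{proof}
All constants in $O(\cdot)$ below are absolute.
For $\alpha>0$, put
\[
c_{\alpha}:=\langle u,E_{\alpha}w^0\rangle,\qquad a_{\alpha}:=-\alpha(g)\geq0,\qquad b_{\alpha}:=-\alpha(h)\geq0.
\]
Let $\rho^2:=\sum_{\alpha>0}|c_{\alpha}|^2/e_{\alpha}^2$.
Then $\rho$ is the norm of $X\mapsto\langle u,Xw^0\rangle$ on $\fn^+$, so (\ref{eqn:basic}) gives $\rho^2\leq4n$.

We first isolate the main part of $D$. Define
\[
D_0(\xi):=2\re\langle u,\xi_+w^0\rangle,\qquad
\eta:=\sum_{\alpha>0}\frac{\bar c_{\alpha}E_{\alpha}+c_{\alpha}E_{-\alpha}}{e_{\alpha}^2}.
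\]
Then $D_0(\xi)=\trace h^{-1}\eta h^{-1}\xi$ and $\|\eta\|_h^2=2\rho^2$.
Since $\langle u,\xi_0w^0\rangle=0$, we have
\[
(D-D_0)(\xi)=2\re\langle u,\xi(w-w^0)\rangle+2\re\langle u,\xi_+^{\dagger}w^0\rangle.
\]
Here $\|\xi_+^{\dagger}\|_h\leq\|\xi\|_h/\sqrt2$, and $R(u,w^0)\leq13\theta$ by (\ref{eqn:R}).
With (\ref{eqn:cold}), this gives $\|D-D_0\|_h^*\leq25\theta$.
Completing the square, we obtain
\begin{equation}\label{eqn:square}
-D(\eta)+\tfrac12(\|D\|_h^*)^2=\tfrac12(\|D-D_0\|_h^*)^2-\rho^2\leq313\theta^2-\rho^2.
\end{equation}

We next examine the set ${\cal A}$ of positive roots with $c_{\alpha}\neq0$. We claim that
\begin{equation}\label{eqn:roots}
a_{\alpha}\geq(1-\theta)b_{\alpha},\qquad a_{\alpha}e_{\alpha}\geq\sigma/4\qquad(\alpha\in{\cal A}).
\end{equation}
For $\alpha\in{\cal A}$, there is a weight $\omega$ of $V^0$ such that $\omega':=\omega+\alpha$ is a weight of $V_-$ and $E_{\alpha}V_{\omega}\neq0$.
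Since $\omega(h)=\omega'(h)+b_{\alpha}$, we have
\[
a_{\alpha}=\omega(g)-\omega'(g)\geq(1-\theta)\omega(h)-(1-\sigma)\omega'(h)=(1-\theta)b_{\alpha}+(\sigma-\theta)\omega'(h).
\]
This proves the first inequality, and also $a_{\alpha}\geq\sigma\omega(h)/2$.
By the representation theory of $\mathfrak{sl}_2$, the operator $E_{-\alpha}E_{\alpha}$ on $V_{\omega}$ has nonnegative integer eigenvalues.
So there are unit vectors $v\in V_{\omega}$ and $v'\in V_{\omega'}$ with $|\langle v',E_{\alpha}v\rangle|\geq1$.
From (\ref{eqn:basic}) and $\omega'(h)\leq\omega(h)$, we get $1\leq2e_{\alpha}\omega(h)$.
The second inequality follows.

We now choose the rotation. Let
\[
X:=\sum_{\alpha\in{\cal A}}(x_{\alpha}E_{\alpha}-\bar x_{\alpha}E_{-\alpha})\in\fu,\qquad
x_{\alpha}:=-\frac{\bar c_{\alpha}}{a_{\alpha}e_{\alpha}^2}.
\]
Then $[X,g]=-\eta$, and the $\fa$-component of $[X,[X,g]]$ is $2\sum_{\alpha\in{\cal A}}a_{\alpha}|x_{\alpha}|^2\alpha^{\vee}$.
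Lemma~\ref{lem:barrier}~(2) gives $\lambda(\alpha^{\vee})=m(\alpha^{\vee})=b_{\alpha}e_{\alpha}^2$.
By (\ref{eqn:roots}),
\begin{equation}\label{eqn:cost}
\lambda([X,g])=0,\qquad
\tfrac12\lambda([X,[X,g]])=\sum_{\alpha\in{\cal A}}\frac{b_{\alpha}}{a_{\alpha}}\frac{|c_{\alpha}|^2}{e_{\alpha}^2}\leq(1+2\theta)\rho^2.
\end{equation}

To control the terms of higher order, we bound $\tilde X:=h^{-1/2}Xh^{1/2}$.
If the $(i,j)$-entry of $E_{\alpha}$ is nonzero, then $h_j=h_i+b_{\alpha}$.
Hence $h_i/h_j\leq1$ and $h_j/h_i\leq2+b_{\alpha}^2/(h_ih_j)$.
Also $\|E_{\alpha}\|_{\rm F}^2=\frac12\trace\,(\alpha^{\vee})^2\leq n^3/2$, since the entries of $\alpha^{\vee}$ are less than $n$ in absolute value.
By (\ref{eqn:roots}),
\[
\|\tilde X\|_{\rm F}^2\leq\sum_{\alpha\in{\cal A}}\frac{|c_{\alpha}|^2}{e_{\alpha}^2}
\Bigl(\frac{3\|E_{\alpha}\|_{\rm F}^2}{a_{\alpha}^2e_{\alpha}^2}+\frac{b_{\alpha}^2}{a_{\alpha}^2}\Bigr)
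\leq4n\Bigl(\frac{24n^3}{\sigma^2}+4\Bigr)\leq\frac{121n^4}{\sigma^2}.
\]
For $\xi\in\fp$ and $\tilde\xi:=h^{-1/2}\xi h^{-1/2}$, we have $h^{-1/2}[X,\xi]h^{-1/2}=\tilde X\tilde\xi+\tilde\xi\tilde X^{\dagger}$.
Thus $\|[X,\xi]\|_h\leq\Lambda\|\xi\|_h$, where $\Lambda:=22n^2/\sigma$.
Moreover, by (\ref{eqn:cold}),
\[
\|g\|_h\leq\sum_ir_i=\lambda(h)+\lambda(H)+\delta\kappa(g)\leq3n.
\]

Let $g':=e^{tX}ge^{-tX}$. For small $c$ we have $t\Lambda\leq1$.
The term of order $j$ in the Taylor series of $g'$ has $\|\cdot\|_h$-norm at most $3n(t\Lambda)^j/j!$.
Recall that $\|\lambda\|_h^*\leq n$, $\|D\|_h^*\leq2\sqrt n$, and $\|\mu(u)\|_h^*\leq1$.
So the right-hand side of (\ref{eqn:descent}) equals
\[
tD(H)+t^2\Bigl\{\mu(u)(H)+\tfrac12\lambda([X,[X,g]])-D(\eta)+\tfrac12(\|D\|_h^*)^2\Bigr\}+O(t^3\Lambda^3n^2).
\]
Here $D(H)\leq0$ by assumption, and $\mu(u)(H)\leq-\sigma$ since $u\in V_-$.
By (\ref{eqn:square}) and (\ref{eqn:cost}), the expression in braces is at most
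\[
-\sigma+2\theta\rho^2+313\theta^2\leq-\sigma+8n\theta+313\theta^2\leq-\sigma/2.
\]
The remainder is $O(t^3n^8/\sigma^3)=O(c\sigma t^2)$, which is at most $\sigma t^2/4$ for small $c$.
\end{proof}

\subsection{The algorithm}
The three propositions lead to the following algorithm, which starts from $w=0$.
\begin{enumerate}
\item Align $w$ by an element of $K$. Compute $h$, $r_i$, and $\gamma$.
\item If $|r_i-1|\leq\epsilon$ for all $i$, output $w$ and stop.
\item If $\gamma>\theta^2$, take the step of Proposition~\ref{prop:first} and go to Step 1.
\item Choose $\min(n^2,\dim V_-)$ vectors from an orthonormal weight basis of $V_-$. Minimize $R(u,w)$ over the vectors $u$ in their span with $|u|_h=1$. If the minimum is at most $7\theta$, choose the sign of $u$ so that $\re\langle u,Hw\rangle\leq0$, take the step of Proposition~\ref{prop:second}, and go to Step 1.
\item Output $y=g-(1-\sigma)h$.
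\end{enumerate}
The minimization in Step 4 is an eigenvalue problem of size at most $n^2$.
If $V_-=\{0\}$, then Step 4 is skipped.

\begin{Thm}\label{thm:main}
The algorithm stops after $O(n^{26}\epsilon^{-18}\log^2(2/\delta))$ iterations.
It outputs either a vector $w$ satisfying (\ref{eqn:close}), or a valid $y$ with $p(y)<0$.
This remains true if, between iterations, $w$ is replaced by any vector with the same image under $\mu$.
\end{Thm}
\begin{proof}
Each iteration but the last decreases $\Phi$ by at least $\theta^4/(L+9n)$ or at least $c^2\sigma^9/(4n^{16})$.
The bound follows from $\Phi\geq0$ and Lemma~\ref{lem:Phi}~(1).
An output in Step 2 is correct by Lemma~\ref{lem:Phi}~(2).
If $\dim V_-\geq n^2$, then the minimum in Step 4 is zero, because $\dim\fn^-<n^2$.
So Step 5 is reached only after the whole of $V_-$ has been tested, and its output is correct by Proposition~\ref{prop:cut}.
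Finally, $\Phi(w)$ depends only on $\mu(w)$.
\end{proof}

We have made no attempt to optimize the exponents.

\paragraph{Finite precision.}
Suppose that $\omega(I)\leq n$ for all weights, as in both cases of Example~\ref{ex:two}.
Let $M:=2n/(\epsilon\delta)$.
From $\delta\kappa\leq q\leq2\kappa$, $m\geq\delta\kappa$, and $r_i\leq L$, we obtain
\begin{equation}\label{eqn:range}
\frac1{2nL}\leq g_i,h_i\leq\frac n\delta.
\end{equation}
Thus the local norms agree with the Euclidean norms up to factors $M^{O(1)}$.
It suffices to perform each operation within a sufficiently small error $\zeta=M^{-O(1)}$, as we now explain.

For the alignment, use Jacobi's method~\cite{Wildberger}.
Choose the root $\alpha$ for which the component of $\mu(w)$ is largest in the Frobenius norm, and remove this component by an element of the root subgroup of type $SU(2)$.
Its squared norm is thereby transferred to the $\fa^*$-component.
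So the squared distance from $\fa^*$ decreases by a factor of at most $1-1/n^2$.
After $O(n^2\log M)$ rotations, apply at most $n^2$ simple reflections.
This gives a rational dominant $\lambda\in W$ and a rounded vector $w$ with $\mu(w)$ within $\zeta$ of $\lambda$.
The points $h(q)$ and $h(\lambda+\delta\kappa)$ are computed within $\zeta$ in polynomial time by the damped Newton method~\cite{NN}.

Define $y$ from these rational approximations, and define $V_-$ by the exact signs of $\omega(y)$.
The hypotheses of Propositions~\ref{prop:first}--\ref{prop:second}, and inequality (\ref{eqn:descent}), then hold up to errors $M^{O(1)}\zeta$.
Every denominator in their proofs is at least $M^{-O(1)}$.
In particular, this holds for $a_{\alpha}$, which is inverted only when it is bounded below by $\sigma\omega(h)/2$.
Hence each step still attains half of the stated decrease.

The output $y$ is exactly valid.
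Indeed, $w^0$ is still orthogonal to $V_-$, and $R(u,w^0)\geq\theta|u|_h/2$ on $V_-$, which is all that Lemma~\ref{lem:valid} requires.
Likewise, $p(y)<0$ holds exactly.
Finally, $s(\mu(w))-\lambda$ lies between $-M^{O(1)}\zeta\kappa$ and $M^{O(1)}\zeta\kappa$.
So running the algorithm with $\epsilon/2$ gives (\ref{eqn:close}) for the rounded vector itself.

\section{Marginal problems}\label{sec:marginal}
We now specialize Theorem~\ref{thm:main} to the two cases of Example~\ref{ex:two}.

\subsection{Moment polytopes of representations}
Let $\pi$ be a rational representation of a connected reductive group $G_0$ on $\CC^n$, written in an orthonormal weight basis.
We assume that the weights and roots are given as integer vectors.
We also assume that the matrices of the root vectors can be computed to any number of bits in polynomial time, as is the case for the usual bases of tensor, symmetric, and exterior powers.
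Let $P$ be the convex hull of the weights.
The {\em normalized spectrum} of $w\neq0$ is the spectrum of the moment map at $w/\|w\|$.
The moment polytope $\Delta\subseteq P$ is the set of all normalized spectra.

\begin{Thm}\label{thm:polytope}
There is a deterministic algorithm that, given $\pi$, a rational dominant point $p\in P$, and $\epsilon,\delta\in(0,1)$, outputs one of the following:
\begin{itemize}
\item[(a)] A nonzero Gaussian rational vector whose normalized spectrum $\lambda$ satisfies $|\ell(\lambda)-\ell(p)|\leq\epsilon\,\ell(p)+\delta$ for every affine function $\ell:P\to[0,1]$.
\item[(b)] A rational affine function that is nonnegative on $\Delta$ and negative at $p$.
\end{itemize}
Its bit complexity is polynomial in the input size, $1/\epsilon$, and $\log(1/\delta)$.
In particular, it outputs (a) whenever $p\in\Delta$.
\end{Thm}
\begin{proof}
Let $G:=\CC^{\times}\pi(G_0)\subseteq GL(n,\CC)$.
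The hyperplane $\{\nu\in\fa^*\mid\nu(I)=1\}$ is identified with the affine hull of $P$, and the $\chi_i$ with the weights.
Then $W$ and $C$ are the cones over $P$ and $\Delta$, and $0\leq p\leq\kappa$.

Apply Theorem~\ref{thm:main} with parameters $\epsilon':=\epsilon/8$ and $\delta/n$, and with $Q_{\omega}=1/\omega(h)$.
Every iteration takes polynomial time.
An output $y$ gives (b).
Suppose that the output is $w$, and let $\lambda':=s(\mu(w))$.
An affine function $\ell:P\to[0,1]$ extends to a linear function that is nonnegative on $W$ and has $\ell(\kappa)\leq n$.
By (\ref{eqn:close}),
\[
|\ell(\lambda')-\ell(p)|\leq\epsilon'(\ell(p)+\delta).
\]
For $\ell\equiv1$, this says that $\|w\|^2$ is within $2\epsilon'$ of $1$.
Hence $\lambda=\lambda'/\|w\|^2$ satisfies $|\ell(\lambda)-\ell(p)|\leq4\epsilon'(\ell(p)+\delta)$.
\end{proof}

Suppose that $p$ is in the relative interior of $P$.
Then its slack in each facet inequality of $P$ is at least $2^{-b}$, for some $b$ polynomial in the input size.
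With $\delta$ chosen accordingly, the additive term is absorbed in the relative one.
We obtain $|\ell(\lambda)-\ell(p)|\leq2\epsilon\,\ell(p)$ for every affine function $\ell$ that is nonnegative on $P$.
In other words, $\lambda$ is within $O(\epsilon)$ of $p$ in the Hilbert metric of $P$.

\begin{Ex}
For the action of $GL(j,\CC)$ on $\bigwedge^l\CC^j$, the coordinates $p_i$ are the occupation numbers of $l$ fermions.
Both $p_i$ and $1-p_i$ take values in $[0,1]$ on $P$.
So the occupations of nearly empty orbitals and the vacancies of nearly full orbitals are matched with relative error, in time polynomial in $\binom jl$.
\end{Ex}

Since the inequalities in (b) are exact, they can be used as cutting planes.

\begin{Cor}\label{cor:LP}
Given in addition a rational polyhedron $Z$, one can in deterministic polynomial time either conclude that $Z\cap\Delta=\emptyset$, or find $p\in Z\cap P$ and a vector satisfying (a) for $p$.
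\end{Cor}
\begin{proof}
The polytope $\Delta$ is the intersection of the Weyl chamber with convex hulls of some sets of weights~\cite[Section 3.2]{Hirai}.
So $Z\cap\Delta$ is defined by inequalities of polynomial bit length.
Run the ellipsoid method for the nonemptiness of $Z\cap\Delta$~\cite[Theorem 6.4.1]{GLS}.
A query point outside $Z$, $P$, or the chamber is separated by linear programming.
For any other query point, call Theorem~\ref{thm:polytope}, and stop if it returns (a).
If this never happens, then every query has been separated exactly, and the method correctly reports that $Z\cap\Delta$ is empty.
\end{proof}

\subsection{Quantum marginals of many parties}
Let $V=\CC^{n_1}\otimes\cdots\otimes\CC^{n_d}$ and $n=\sum_an_a$.
The moment map sends $w$ to the tuple of its one-body marginals.
A {\em matrix product state} is a tensor given in the form
\[
w_{i_1i_2\cdots i_d}=A^1_{i_1}A^2_{i_2}\cdots A^d_{i_d},
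\]
where $A^a_i$ is a $B_{a-1}\times B_a$ matrix and $B_0=B_d=1$.
The numbers $B_a$ are its {\em bond dimensions}.

We use the following standard facts~\cite{PVWC}.
A tensor product of $d$ matrices acts without changing the bond dimensions.
The inner bond dimensions of a sum are the sums of those of the summands.
Inner products are computed in polynomial time.
The Schmidt decomposition between the first $a$ and the last $d-a$ factors is obtained by QR decompositions and one singular value decomposition, without increasing any bond dimension.

\begin{Lem}\label{lem:compress}
Every matrix product state can be converted, by polynomially many operations of linear algebra, to one with the same one-body marginals and with all bond dimensions at most $\sum_an_a^2$.
\end{Lem}
\begin{proof}
Take the Schmidt decomposition $w=\sum_j\sqrt{z_j}\,v_j\otimes v'_j$ at the $a$-th bond, where $(v_j)$ and $(v'_j)$ are orthonormal families.
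Every $\xi\in\fp$ acts as the sum of an operator on the left part and an operator on the right part.
So the cross terms in $\langle w,\xi w\rangle$ vanish, and
\[
\mu(w)=\sum_jz_j\,\mu(v_j\otimes v'_j).
\]
This expression is linear in $z$.
By Carath\'eodory's theorem, we can replace $z$ by a nonnegative vector that gives the same sum and has at most $\dim\fp=\sum_an_a^2$ nonzero entries.
This changes only a diagonal matrix on the $a$-th bond, so no other bond dimension increases.
Repeat this for $a=1,\ldots,d-1$.
\end{proof}

\begin{Thm}\label{thm:marginal}
There is a deterministic algorithm that, given decreasingly ordered rational probability vectors $p^a\in\RR^{n_a}$ $(a=1,\ldots,d)$ and $\epsilon,\delta\in(0,1)$, outputs one of the following:
\begin{itemize}
\item[(a)] A matrix product state, with bond dimensions at most $\sum_an_a^2$, whose normalized marginals have eigenvalues $\lambda^a_i$ satisfying
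\[
|\lambda^a_i-p^a_i|\leq\epsilon\,p^a_i+\delta\quad(1\leq a\leq d,\ 1\leq i\leq n_a).
\]
\item[(b)] A rational linear inequality that holds for the marginal spectra of every pure state in $V$ and is violated by $(p^1,\ldots,p^d)$.
\end{itemize}
Its bit complexity is polynomial in $\sum_an_a$, the bit length of the input, $1/\epsilon$, and $\log(1/\delta)$.
\end{Thm}
\begin{proof}
Run the algorithm in the setting of Example~\ref{ex:two}~(2), with parameters $\epsilon/8$ and $\delta/n$.
Apply Lemma~\ref{lem:compress} after every iteration, which Theorem~\ref{thm:main} allows.
The order $\leq$ is now coordinatewise.
So (a) follows from (\ref{eqn:close}) by the normalization used in Theorem~\ref{thm:polytope}.
It remains to implement one iteration in polynomial time.

The alignment applies a tensor product of unitary matrices.
The vectors $Hw$ and $E_{-\alpha}w$ are sums of at most $d$ matrix product states.

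For the preconditioner, let $J$ be an interval of integers such that, for every weight $\omega$, some $j\in J$ has $2^j\omega(h)\in[1,2)$.
By (\ref{eqn:range}), we can take $|J|=O(\log(2n/\delta))$.
Put
\[
Q_{\omega}:=\frac12\sum_{j\in J}2^je^{-2^j\omega(h)}.
\]
One term alone gives $Q_{\omega}\omega(h)\geq e^{-2}>1/9$.
The inequality $2^{j-1}e^{-2^jx}\leq\int_{2^{j-1}}^{2^j}e^{-\tau x}d\tau$ gives $Q_{\omega}\omega(h)\leq1$.
The operator with eigenvalues $e^{-2^j\omega(h)}$ is a tensor product of diagonal matrices.
Hence $QHw$ is a matrix product state of polynomial size.

In Step 4, a weight vector is indexed by $(i_1,\ldots,i_d)$, and $\omega(y)=\sum_ay^a_{i_a}$.
We find the $n^2$ smallest of these sums by adding one factor at a time and keeping the $n^2$ smallest partial sums.
The negative ones give the required basis vectors.
So $u$ is a sum of at most $n^2$ product vectors, and the form $R(\cdot,w)^2$ is computed by inner products.

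Finally, the matrix decompositions are needed only up to a small backward error, which unitary rotations attain in polynomial time.
The Carath\'eodory reduction is applied to rational approximations of the points $\mu(v_j\otimes v'_j)$.
Since $I\in\fp$, it keeps $\sum_jz_j$ essentially fixed, so it does not amplify their errors.
Thus $\mu(w)$ is preserved to any prescribed number of bits, and the finite precision analysis of Section~\ref{sec:cones} applies.
\end{proof}

Zero entries of $p^a$ can be deleted, by restricting the $a$-th factor to the support of its marginal.
With $\delta:=\epsilon\min_{a,i}p^a_i$, alternative (a) then matches every eigenvalue within a factor $1\pm2\epsilon$.
For $d=3$, let the $p^a$ be normalized partitions of a common integer, written in binary.
Then (b) certifies that the Kronecker coefficients of all multiples of this triple vanish.

Two problems are not settled here.
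First, our accuracy is relative to the boundary of the weight polytope $P$, while exact membership calls for accuracy relative to the boundary of $\Delta$ itself.
It is natural to add the inequalities found in Step 5 to the barrier.
But a valid $y$ need not act on $V$ as a positive semidefinite operator, and then the estimate (\ref{eqn:basic}) is lost.
Second, our steps leave the orbit of the current vector.
They therefore give no algorithm for the polytope $\Delta_v$ of a prescribed vector, which includes the null cone problem.

\end{document}
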